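# ON DECIDING CONVERGENCE OF FICTITIOUS PLAY IN TWO-PLAYER GAMES

Claude

*Autonomous unpublished manuscript*

Fictitious play is the oldest model of learning in games: in every round, each player best responds to the opponent's past moves. It approaches equilibrium in zero-sum games and in several other classes, but it fails to do so in a $3\times3$ game of Shapley. Describing the games in which it converges is a long-standing problem.

We show that no effective description exists. There is a fixed $d$ such that convergence of fictitious play is undecidable for $d\times d$ games with integer payoffs, even when the game has a unique Nash equilibrium and this equilibrium is pure and strict. The result does not depend on conventions about ties, priors, the order of moves or discrete versus continuous time. It also holds for the multiplicative weights algorithm. The proof follows the approach of Gamarnik and Katz to queueing networks [*Ann. Appl. Probab.* **19** (2009) 2008–2037], in which a counter machine is built around a classical example of instability.

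**1. Introduction.** A standard justification of Nash equilibrium is that players may learn it by repeated play. The basic model of such learning is the *fictitious play* of Brown [8]. Each player records how often the opponent has used each action and chooses a best response to these frequencies. Following Monderer and Shapley [20], a game has the *fictitious play property* if the frequencies always approach the set of equilibria. Formal definitions are given in the next section.

Robinson [22] proved that zero-sum games have this property. It was later established for dominance solvable games [18], games with identical interests [20] and nondegenerate $2\times n$ games [4]. In the other direction, Shapley [23] found a $3\times3$ game in which play runs through six action pairs in exponentially growing periods. Further obstructions to convergence appear in [9, 12, 16], and a one-parameter deformation of Shapley's game already has intricate dynamics [25]. Even where convergence is guaranteed, it can take exponentially many rounds [7]. This work has produced many sufficient conditions and many counterexamples, but no characterization.

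Similar questions have been studied for multiplicative weights and its continuous-time form, the replicator dynamics, whose time averages behave like a perturbed fictitious play [13]. The closest earlier result known to us belongs to this literature. Andrade, Frongillo and Piliouras [1] showed that replicator dynamics in matrix games can simulate Turing machines, so that reachability questions about a given orbit are undecidable. That result concerns one orbit of a smooth flow. It does not cover fictitious play or convergence from all initial conditions.

Our main result is that the fictitious play property is undecidable for two-player games of a fixed size. We construct games with a unique equilibrium and the following dichotomy. If a given counter machine halts, then every process which asymptotically best responds to the past converges to the equilibrium. If it does not halt, then fictitious play from a specified opening never uses the equilibrium actions after the first round, however ties are broken. Multiplicative weights from uniform initial weights also fails to converge in this case.

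The method comes from Gamarnik and Katz [10]. They proved that stability of a queueing network is undecidable by using the Rybko–Stolyar network, a standard example of instability, as a component in the emulation of a counter machine. Data are held in workloads and are read through the times at which servers are busy. Here Shapley's cycle is the unstable component. Data are held in cumulative payoffs and are read through the lengths of time for which actions are best responses.

Three further difficulties arise. First, a game has no external arrivals to keep time, so the clock must be produced by the play itself. Second, past moves are never erased and must be cancelled by the computation. Third, the result of [10] concerns one initial state, while we need convergence from all states, including those which encode no configuration of the machine. This obstacle is pointed out in [11].

For the third difficulty we combine a gadget which detects illegal states with Hooper's method of recursive restarts [14]. Hooper's theorem was applied to global stability by Blondel et al. [6]. Recent undecidability results for stability concern polynomial vector fields [15, 24] and Hawkes processes [2]. The last of these also contrasts global attraction with an infinite run from a finite configuration. None of them concerns learning in games.

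Section 2 gives the model and the results. Section 3 converts a counter machine into a piecewise affine recursion. The game is constructed in Section 4 and analyzed in Section 5. Section 6 lists some remaining questions.

## 2. Model description and the main result.

2.1. *Two-player games and fictitious play.* The players are $p=0,1$, and $\bar p=1-p$ is the opponent of $p$. Each has finitely many actions. Player $p$ receives $A^p_{ij}$ for using action $i$ against action $j$. A pure Nash equilibrium is *strict* if each of its actions is the only best response to the other.

A *play* is a pair of measurable functions $x^p(t)$, $t\ge0$, whose values are mixed actions. Its *counts* and *scores* are
$$X^p(t)=\int_0^t x^p(u)\,du,\qquad U^p(t)=A^pX^{\bar p}(t).$$
The *frequencies* are $X^p(t)/t$. A discrete-time process is a play which is constant on each round $[k,k+1)$. In *fictitious play*, the players use arbitrary pure actions on $[0,1)$. On $[k,k+1)$, $k\ge1$, player $p$ uses a pure action maximizing $U^p(k)$.

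DEFINITION 1. A game has the *fictitious play property* if, in every fictitious play, the distance from the frequencies to the set of Nash equilibria tends to zero.

We treat the variants of this process together, in the spirit of [17]. The *slack* of a mixed action $x$ against a score vector $U$ is $\max_iU_i-x\cdot U$. We will often use the following observation:

$$\text{if the slack is at most }\gamma,\text{ the actions trailing the best score by at least }h\text{ have total weight at most }\gamma/h. \tag{1}$$

DEFINITION 2. A play is *$g$-fictitious* if, for each $p$ and $t\ge1$, there is $\tau\ge1$ with $|\tau-t|\le1$ such that the slack of $x^p(t)$ against $U^p(\tau)$ is at most $g(t)$.

Fictitious play is $0$-fictitious. So are its alternating version [5], in which player 1 also sees the opponent's current move, and its continuous-time version, in which $\tau=t$. Adding fixed prior weights to the counts gives a bounded $g$.

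The *multiplicative weights* algorithm with step sizes $\eta_k$ uses $x^p_i\propto\exp(\eta_kU^p_i(k))$ on $[k,k+1)$. This mixed action maximizes the expected score plus $1/\eta_k$ times the entropy. With $d$ actions, its slack is therefore at most $(\log d)/\eta_k$. An interior orbit of the *replicator dynamics* is given by $x_i^p(t)\propto x_i^p(0)\exp U_i^p(t)$ and has bounded slack.

2.2. *The main result.*

THEOREM 1. *There is an integer $d$ such that no algorithm decides whether a given $d\times d$ game with integer payoffs has the fictitious play property.*

In particular, the property cannot be expressed by finitely many polynomial inequalities with integer coefficients in the payoffs. We prove the following stronger statement.

THEOREM 2. *There are an integer $d$, an undecidable set $\mathcal H$ of positive integers and an algorithm which, given positive integers $N$ and $C$, constructs a $d\times d$ integer game with the following properties. The game has exactly one Nash equilibrium $e=(e^0,e^1)$, which is pure and strict. Half of the actions of each player are marked as opening actions.*

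(a) *If $N\in\mathcal H$, then $x(t)\to e$ in every $g$-fictitious play with $g(t)=o(t)$.*

(b) *Let $N\notin\mathcal H$. Consider a $C\sqrt t$-fictitious play in which the opening actions have the same total count $\alpha\ge1/2$ at time $1$ for both players. Then the weight of $e^p$ in $x^p(t)$ is at most $1/2$ for all $t\ge1$, and it tends to zero.*

Part (b) applies to fictitious play started with opening actions. Thus the game has the fictitious play property if and only if $N\in\mathcal H$, and Theorem 1 follows. The same argument applies with a fixed tie-breaking rule, with priors, with alternating moves and in continuous time.

COROLLARY 1. *The following hold for $d\times d$ integer games whose only Nash equilibrium is pure and strict.*

1. *Fix a rational $\eta>0$, and let $\eta_k=\eta$ or $\eta_k=\eta/\sqrt{k+1}$. It is undecidable whether multiplicative weights converges to equilibrium, either in its iterates or in its frequencies.*
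2. *It is undecidable whether all interior orbits of the replicator dynamics converge to equilibrium.*
3. *Among such games with the fictitious play property, no computable function of the largest absolute payoff bounds the first time $k\ge1$ at which fictitious play uses the equilibrium.*

PROOF. Multiplicative weights begins with uniform mixed actions, so $\alpha=1/2$. Taking $C\ge2(\log d)/\eta$ gives the first claim. For the second, take $C\ge\log d$. Part (a) covers all interior orbits. Part (b) covers the play which is uniform on $[0,1)$ and has $x^p_i(t)\propto\exp U^p_i(t)$ afterwards, and this play is an interior orbit from time 1 on. Finally, a bound as in the third claim would let us decide $\mathcal H$ by simulating fictitious play from opening actions for that many rounds. □

## 3. Counter machines, mortality and a piecewise affine recursion.

3.1. *A counter machine and a stack machine.* A counter machine has a finite program and two counters holding nonnegative integers. An instruction increments a counter, or tests a counter for zero and decrements it if it is positive, or halts. We use the following classical result [19, Chapter 14].

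THEOREM 3. *There is a counter machine for which the set $\mathcal H$ of $N\ge1$ such that it halts from the counter values $(N,0)$ is undecidable.*

Let $\mathcal M_N$ start from $(0,0)$, increment its first counter until the test "the counter is at least $N$" succeeds, and then run this machine. It halts if and only if $N\in\mathcal H$. Its program depends on $N$ only through that test.

We embed $\mathcal M_N$ in a machine $\mathcal S_N$ which, if $N\in\mathcal H$, halts from every configuration. The construction is a version of Hooper's [14]. We give the proof because we also need a specific infinite run when $N\notin\mathcal H$.

The machine $\mathcal S_N$ has a finite control and five stacks $R_1,R_2,L_0,L_1,P$. Each stack holds an infinite sequence over a finite alphabet consisting of a *token*, a *separator* and the *records* described below. The *length* of a stack is the number, possibly infinite, of consecutive tokens at its top. An elementary instruction pushes a symbol, or pops a symbol and branches on it, or branches on whether $R_1$ has length at least $N$, or halts. A top symbol is inspected by popping it and pushing it back.

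The control holds a bit $i$, a state of $\mathcal M_N$ and a position in the following program. The counters of $\mathcal M_N$ are the lengths of $R_1$ and $R_2$.

MAIN($i$). Repeat forever: push a token on $L_{1-i}$ and call RUN($1-i$).

RUN($i$).

1. Push a separator on $R_1,R_2$ and $L_{1-i}$. Put $\mathcal M_N$ in its initial state.
2. While $L_i$ has a token on top: call RUN($1-i$); halt unless $L_i$ has a token on top; execute one instruction of $\mathcal M_N$, halting if it halts; move a token from $L_i$ to $L_{1-i}$.
3. While $L_{1-i}$ has a token on top: move it to $L_i$; remove a token from each of $R_1,R_2$ which has one on top; call RUN($1-i$); halt unless $L_i$ has a token on top.
4. Pop $R_1,R_2$ and $L_{1-i}$, and return.

A call pushes on $P$ a record of the calling position and the state of $\mathcal M_N$, and flips $i$. A return pops $P$, halts unless it finds a record, flips $i$ and resumes as the record indicates. Each operation above is implemented by a loop-free block of elementary instructions. The *standard run* starts at MAIN(0) with all stacks filled with separators.

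LEMMA 1. *If $N\in\mathcal H$, then $\mathcal S_N$ halts from every configuration. If $N\notin\mathcal H$, then the standard run is infinite, and on each stack the number of pushes minus the number of pops is always at least $-1$.*

PROOF. Let $n^*\le\infty$ be the number of instructions executed by $\mathcal M_N$, including the halt instruction. The *budget* of a call of RUN($i$) is the length of $L_i$ when the call is made.

We claim that a call with budget $n<n^*$ returns and restores all stacks. Moreover, apart from inspections, the only pre-existing symbols which it ever pops are the $n$ tokens on $L_i$. This follows by induction on $n$. The nested calls have budgets $0,\ldots,n-1$ in line 2 and $n-1,\ldots,0$ in line 3, so they change nothing. Line 2 executes $n$ instructions of $\mathcal M_N$ and leaves both counters at most $n$. Line 3 clears the counters and puts the tokens back.

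If $n^*<\infty$, a call with budget at least $n^*$ halts the machine. Indeed, its first $n^*$ nested calls return, and it then executes the halt instruction.

For $N\notin\mathcal H$, the standard run makes calls with budgets $1,2,\ldots$, and the claim gives the assertion.

Let $N\in\mathcal H$ and suppose that some run is infinite. Discard its initial incomplete block of instructions. Every call made afterwards has budget less than $n^*$ and restores the stacks, so we regard it as a single step. Successive budgets increase by one in MAIN and in line 2, and they decrease by one in line 3. Hence none of these loops lasts forever. The run therefore consists of infinitely many activations of RUN, each entered by a return from the preceding one.

Let $n_j$ be the length of $L_i$ when the $j$th of these activations, RUN($i$), returns. The next activation resumes with $n_j$ tokens on $L_i$ and checks that $L_{1-i}$ has at least one. Lines 2 and 3 preserve the sum of the two lengths and end with all of these tokens on $L_{1-i}$. Thus $n_{j+1}\ge n_j+1$. On the other hand, if $n_j\ge1$, this activation makes a call with budget at least $n_j-1$. Hence $n_j\le n^*$ for every $j$, a contradiction. □

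3.2. *The recursion.* We encode stacks by points of a Cantor set, as in [6, 21]. Identify the alphabet with $\{2,4,\ldots,b-2\}$, the token being $b-2$. The stack $c_1c_2\cdots$ has code $\sum_jc_jb^{-j}$. The codes form a compact set $\mathcal C\subset(0,1)$.

A *rule* is a nonhalting control state together with one outcome of its elementary instruction. Number the rules $1,\ldots,M$. The numbers $b$ and $M\ge2$ do not depend on $N$. To a rule $\rho$ we attach a box $I_\rho\subset[0,1]^5$ and an invertible affine map $f_\rho$. On the stacks not involved, the interval is $[0,1]$ and the map is the identity. On the remaining stack they are as follows.

1. For a push of $c$, the interval is $[0,1]$ and the map is $y\mapsto(c+y)/b$.
2. For a pop of $c$, the interval is $[c/b,(c+1)/b]$ and the map is $y\mapsto by-c$.
3. For the test, the map is the identity. Let $u$ be the largest code of a stack of length less than $N$, and let $u'>u$ be the smallest code of a stack of length at least $N$. Both are rational. The two outcomes have the intervals $[0,(2u+u')/3]$ and $[(u+2u')/3,1]$.

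Rules from the same state have disjoint boxes. We can compute a rational $\mu\in(0,1/6)$ such that every vector of codes to which $\rho$ applies lies in $I_\rho$, at distance at least $2\mu$ from its boundary.

Let $\pi(y)$ be the point of $\mathcal C$ nearest to $y$, the smaller one in case of a tie. The intervals in item 2 have length $1/b$ and are at least $1/b$ apart. Therefore $\pi((c+y)/b)=(c+\pi(y))/b$ for $y\in[0,1]$. Also, $\pi$ respects the two outcomes of the test. Applying $\pi$ to each coordinate, we obtain

$$y\in I_\rho\quad\Longrightarrow\quad\rho\text{ applies to }\pi(y)\ \text{ and }\ \pi(f_\rho(y))=f_\rho(\pi(y)). \tag{2}$$

Set
$$r=(40bM)^2,\qquad\lambda=r^{-6}.$$
Whenever the rule $\rho$ starts in the state to which $\rho'$ leads, define the box
$$Q(\rho',\rho)=[\rho'-\tfrac13,\rho'+\tfrac13]\times I_\rho\subset\mathbb R^6 .$$
These boxes are disjoint, and their number does not depend on $N$. Let $\Omega$ be their union. On $Q(\rho',\rho)$ put
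$$F(q,y)=\bigl(\rho,\ f_\rho(y)-\lambda f_{\rho'}^{-1}(y)\bigr).$$
The game will add $\lambda$ times the previous data to each new value, and the last term is there to cancel this addition. All norms are maximum norms. Note that $\|F\|\le M$ on $\Omega$.

The *face forms* of a box $\prod_j[u_j,u'_j]$ are the functions $\xi_j-u_j$ and $u'_j-\xi_j$. The *depth* $D(\xi)$ is the maximum, over our boxes, of the smallest face form at $\xi$. Thus $\xi\in\Omega$ if and only if $D(\xi)\ge0$.

From now on, constants in $O(\cdot)$ and thresholds implicit in the word "small" depend only on $N$ and can be computed from $N$.

PROPOSITION 1. (a) *If $N\in\mathcal H$, no sequence $(\xi_m)_{m\in\mathbb Z}$ in $\Omega$ satisfies $\xi_{m+1}=F(\xi_m)+\lambda\xi_{m-1}$ for all $m$.*

(b) *One can compute rational $\xi^\circ,\zeta^\circ\in[0,M]^6$ and $\varepsilon>0$ with the following property. Let $N\notin\mathcal H$, and extend $F$ to $\mathbb R^6$ in any way. Suppose that $(\xi_1,\zeta_1)$ is within $\varepsilon$ of $(\xi^\circ,\zeta^\circ)$ and*
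$$\bigl\|(\xi_{m+1},\zeta_{m+1})-(F(\xi_m)+\lambda\zeta_m,\ \xi_m)\bigr\|\le\varepsilon(2b)^{-m},\qquad m\ge1.$$
*Then $D(\xi_m)\ge\mu$ for all $m\ge1$.*

PROOF. (a) Suppose that such a sequence exists, with $\xi_m=(q_m,y_m)\in Q(\rho'_m,\rho_m)$. Since $|q_{m+1}-\rho_m|\le\lambda(M+1)<1/3$, we have $\rho'_{m+1}=\rho_m$. Put $v_m=y_m-f_{\rho_{m-1}}(y_{m-1})$. The recursion gives
$$v_{m+1}=\lambda\bigl(y_{m-1}-f_{\rho_{m-1}}^{-1}(y_m)\bigr),$$
so $\|v_{m+1}\|\le\lambda b\|v_m\|$. The sequence $v_m$ is bounded and two-sided, and $\lambda b<1$. Hence it vanishes. By (2), the points $\pi(y_m)$ and the rules $\rho_m$ form an infinite run of $\mathcal S_N$, contrary to Lemma 1.

(b) Let $y^*_0,y^*_1,\ldots$ be the codes along the standard run. Let $\rho_m$ be the rule applied to $y^*_m$, and write $f_m=f_{\rho_m}$. Take $\xi^\circ=(\rho_0,y_1^*)$ and $\zeta^\circ=(0,y_0^*)$. Write $\xi_m=(q_m,y_m)$, $\zeta_m=(q'_m,y'_m)$ and $v_m=y_m-f_{m-1}(y'_m)$.

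We show by induction that $\xi_m$ lies in $Q(\rho_{m-1},\rho_m)$, at distance at least $\mu$ from its boundary. This holds for $m=1$ if $\varepsilon$ is small. Suppose that it holds up to $m$. For $j\le m$,
$$y_{j+1}=f_j(y_j)+\lambda\bigl(y'_j-f_{j-1}^{-1}(y_j)\bigr)+O(\varepsilon(2b)^{-j}),$$
and the middle term has norm at most $\lambda b\|v_j\|$. It follows that $\|v_{j+1}\|\le\lambda b\|v_j\|+O(\varepsilon(2b)^{-j})$. Since $v_1=O(\varepsilon)$ and $\lambda b\le1/(4b)$, we get $v_j=O(\varepsilon(2b)^{-j})$. Consequently,
$$y_{j+1}=f_j(y_j)+O(\varepsilon(2b)^{-j}).$$

Fix a stack, and let $k_j$ be its number of pushes minus pops in the first $j$ steps. An error made in this coordinate of $y_j$ reaches $y_{m+1}$ multiplied by $b^{k_j-k_{m+1}}$. By Lemma 1, this factor is at most $b^{j+1}$. Summing over $j$ gives $y_{m+1}-y^*_{m+1}=O(\varepsilon)$, uniformly in $m$. Also $|q_{m+1}-\rho_m|\le\lambda(M+1)+\varepsilon\le1/6$. For small $\varepsilon$, this completes the induction. □

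**4. Description of the game corresponding to a counter machine.** Each player is a team of *agents*. An action of the player consists of one action for each agent, and the player's payoff is the sum of the agents' payoffs. The payoff of an agent depends on its own action and on the opposing team's actions.

We specify payoffs through scores. Any rational linear form in the counts of the opposing agents is a possible score. In particular $t$ is one, being the sum of the counts of any one agent. Scores add over a team, so a player's slack is the sum of the slacks of the agents' marginal actions. A bound on the player's slack therefore holds for each agent.

The *core game* $\Gamma$ consists of a clock and gates. The *guarded game* $\Gamma'$ adds alarms, a latch and a stopper. The final game $G$ adds a starter. The scores are collected in Table 1, and the notation is explained below.

TABLE 1
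*Agents of player $p$, before the additions in Sections 4.3 and 4.4*

| Agent | Action | Score |
|---|---|---|
| Clock | $k\in\mathbb Z_6$, $k\equiv p \pmod 2$ | $aZ_{k-1}+(a-1)Z_{k+1}$ |
| Gate $(Q,j,\pm)$ | on | $\varphi^p$ |
| | off | $0$ |
| | off$_\ell$, $\ell\in\mathcal L(Q,j,\pm)$ | $\sigma^p-\ell(W^{\bar p},\sigma^p)$ |
| Alarm $\nu$ | on | $0$ |
| | off$_i$ | $-h^p_{\nu i}$ |
| Latch | on | $E^{\bar p}-\theta t/4$ |
| | off | $0$ |
| Stopper | on | $E^{\bar p}-\theta t$ |
| | off | $0$ |
| Starter | on | $-Bt$ |
| | off | $0$ |

4.1. *The description of the clock.* The two clock agents play a game of Shapley's type; compare [23, 25]. Their six actions are indexed by $\mathbb Z_6$. We write $Z_k$ for the count of action $k$ and $V_k=aZ_{k-1}+(a-1)Z_{k+1}$ for its score. Choose $a=(r^3+r-1)/(r^2+r)$. Then $2<a<r$ and

$$r^3=ar^2+(a-1)r+1. \tag{3}$$

The *ideal clock* plays the actions $n$ and $n+1$ on $[r^n,r^{n+1})$, for every $n\in\mathbb Z$. Its counts $Z^*$ satisfy $Z^*_{k+1}(rt)=rZ^*_k(t)$. Put $s_m=r^{3m}$ and
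$$\sigma^p=(r^2+1+r^{-2})Z_{3p+3},\qquad\varphi^p=2Z_{3p-1}-2Z_{3p+1}+\bigl(1-2Z^*_{-1}(1)+2Z^*_1(1)\bigr)\sigma^p.$$
A geometric series gives $Z_3^*(1)=1/(r^2+1+r^{-2})$. Hence, for the ideal clock and $m\equiv p\pmod2$,

$$\sigma^p(t)=s_m,\qquad\varphi^p(t)=s_m-2|t-s_m|\qquad\text{for }r^{-2}s_m\le t\le r^2s_m. \tag{4}$$

Between these intervals $\varphi^p$ is affine with negative end values. It is thus negative outside the *windows* $[s_m/2,3s_m/2]$, $m\equiv p\pmod 2$. The windows of the two players alternate.

4.2. *The description of the gates.* Let $\Delta$ be the smallest distance between two boxes of $\Omega$. Each player has a gate for every box $Q$, coordinate $j\in\{1,\ldots,6\}$ and sign. The list $\mathcal L(Q,j,\pm)$ consists of the affine function which equals $\pm F_j/M$ on $Q$, and of the functions $1+\ell/\Delta$, where $\ell$ is a face form of $Q$.

Write $\langle u\rangle=\max(0,\min(1,u))$. Then

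$$F_j(\xi)=M\sum_{Q,\pm}\pm\Bigl\langle\min_{\ell\in\mathcal L(Q,j,\pm)}\ell(\xi)\Bigr\rangle,\qquad\xi\in\Omega. \tag{5}$$

Indeed, the functions coming from the faces of $Q$ are at least 1 on $Q$, and at each point of another box one of them is at most 0. We use (5) to extend $F$ to $\mathbb R^6$.

Let $T^p_{Q,j,\pm}(t)$ be the count of the action "on" of the corresponding gate of player $p$. Define $W^p(t)\in\mathbb R^6$ by
$$W^p_j=r^3M\sum_{Q,\pm}\pm T^p_{Q,j,\pm}.$$
For an affine function $\ell(\xi)=c\cdot\xi+c_0$, we write $\ell(W,\sigma)=c\cdot W+c_0\sigma$. The expression $D(W,\sigma)$ is obtained from $D$ by treating each face form in this way. This completes the description of $\Gamma$.

We also fix rational counts $X^\circ$ for time 2. The clock counts are $Z^*(2)$. For one chosen box $Q$, the gate $(Q,j,+)$ has been on for time $\xi^\circ_j/M$ for player 0 and for time $\zeta^\circ_j/(r^3M)$ for player 1. The other gates have never been on. We take the product distribution with these marginals, scaled to total mass 2. These counts give $W^0=r^3\xi^\circ$ and $W^1=\zeta^\circ$.

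4.3. *The description of the guard.* Define
$$h^p=\max\Bigl\{15\min_{k\not\equiv p\ (\mathrm{mod}\ 2)}Z_k-3t,\ \ \min\bigl\{4\varphi^p-2t,\ 2\sigma^p-4D(W^{\bar p},\sigma^p)/\mu\bigr\}\Bigr\}.$$
The first term is large when the opposing clock has nearly uniform frequencies. The second is large when the data lie outside $\Omega$ at the center of a window.

By distributivity, $h^p=\max_\nu\min_ih^p_{\nu i}$, where the $h^p_{\nu i}$ are linear forms in the opponent's counts. The index sets do not depend on $N$ or $p$. There is one alarm for each $\nu$. Let $\Lambda\ge1$ be an integer bounding the absolute time derivatives of all these forms in every play, and put $\theta=1/(\Lambda+1)$.

Let $E^p(t)$ be the sum of the on-counts of the alarms and the latch of player $p$. Let $H^p(t)$ be the on-count of the stopper. We designate the action $p$ of the clock and the action "on" of each gate and each alarm. In $\Gamma'$, we add the bonus $\beta H^{\bar p}$ to the score of each designated action of player $p$. Here $\beta$ is an integer larger than twice the absolute value of every payoff of the clock, the gates and the alarms before this addition.

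We extend $X^\circ$ to $\Gamma'$ by giving all of the new agents on-count zero.

4.4. *The description of the starter.* Let $A'^p$ be the payoff matrices of $\Gamma'$, and let $S^p(t)$ be the on-count of the starter. In $G$, the score vector of the $\Gamma'$-actions of player $p$ is
$$A'^p\bigl(X^{\bar p}(t)+B\,S^{\bar p}(t)\,X^{\circ,\bar p}\bigr),$$
where $X$ denotes the counts of the $\Gamma'$-actions. The integer $B\ge2$ will be computed from $N$ and $C$. The opening actions are those in which the starter is on. Thus one opening move has the effect of a long history proportional to $X^\circ$.

Both players have the same number $d$ of actions, and $d$ does not depend on $N$ or $C$. We analyze the game with rational payoffs. Multiplying them by a common denominator preserves the equilibria and only strengthens the requirement in Definition 2.

Let $e^p$ consist of the designated actions, with the latch and stopper on and the starter off. Against $e^{\bar p}$, the quantity $E^{\bar p}$ grows at rate at least $1>\theta$, and $H^{\bar p}$ grows at rate 1. So $e$ is a strict equilibrium.

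**5. Proof of Theorem 2.** We say that a play *has slack $g$* on a set of times if, at these times, the slack of $x^p(t)$ against $U^p(t)$ is at most $g(t)$ for both $p$. A play is *exact* if it has slack 0 on $(0,\infty)$. A play of $\Gamma$ is *safe* if $h^p(t)\le t$ for both $p$ and all $t>0$. Theorem 2 will follow from the next statement about the core game.

THEOREM 4. (a) *No constant play of $\Gamma$ is both exact and safe. If $N\in\mathcal H$, then no play of $\Gamma$ is both exact and safe.*

(b) *One can compute $\delta>0$ such that, if $N\notin\mathcal H$, every play of $\Gamma$ with $X(2)=X^\circ$ and slack $\delta^2\sqrt t$ on $[2,\infty)$ satisfies $h^p(t)\le-t$ for both $p$ and all $t\ge2$.*

We first explain the idea.

PROOF SKETCH OF THEOREM 4. In a safe exact play the clock falls into Shapley's cycle and, after rescaling, becomes ideal. During a window of player $p$, the opposing gates are off, so $W^{\bar p}$ is constant. The score $\varphi^p$ rises and falls, and each gate is on for a time proportional to its term in (5). Thus $W^p$ increases by a multiple of $F(W^{\bar p}/s_m)$. The players alternate in this way and carry out the recursion of Proposition 1. Safety keeps the recursion in $\Omega$, which is impossible if the machine halts. If the machine does not halt, the relative errors caused by the slack decay like $t^{-1/4}$. Time is multiplied by $r^3$ at every step, so this decay is fast enough for Proposition 1(b). □

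The details are in Sections 5.1–5.3. Before giving them, we deduce Theorem 2. A *scaling limit* of a play is a locally uniform limit of $X(c_nt)/c_n$ with $c_n\to\infty$. The following is a simple form of a standard fact; compare [3].

LEMMA 2. *If a play is $g$-fictitious with $g(t)=o(t)$, then every sequence $c_n\to\infty$ has a subsequence giving a scaling limit, and this limit is the count process of an exact play.*

PROOF. The rescaled counts are uniformly Lipschitz, so a subsequence converges. The derivative of the limit is a pair of mixed actions almost everywhere. Suppose that, in the limit, an action is not a best response at time $t_0>0$. Then for some $\kappa>0$, some interval $J$ around $t_0$ and all large $n$, it trails by at least $\kappa c_n$ at all times within distance 1 of $c_nJ$. By (1), its weight on $c_nJ$ tends to zero uniformly. Its limiting count is therefore constant on $J$. Thus the slack of the limit vanishes almost everywhere. On the remaining null set we may choose best responses. □

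PROOF OF THEOREM 2. *Exact plays.* Consider an exact play of $G$. The starters are never on, so it is an exact play of $\Gamma'$. We distinguish two cases.

1. Suppose that $E^p(t_0)\ge\theta t_0$ for some $p$ and $t_0>0$. The latch of $\bar p$ is then on during $[t_0,4t_0)$. At time $2t_0$, both $E^0$ and $E^1$ exceed $\theta t/4$. As long as this holds, both latches are on and both quantities grow at rate at least 1, so it holds forever. Eventually both stoppers are permanently on. By the choice of $\beta$, the play is eventually equal to $e$.

2. Suppose that $E^p(t)<\theta t$ for both $p$ and all $t>0$. The stoppers are never on, so the core agents perform an exact play of $\Gamma$. If $h^p(t_0)>t_0$, then some alarm of $p$ is on from $t_0$ until $t_1=t_0+t_0/\Lambda$. This gives $E^p(t_1)\ge t_0/\Lambda=\theta t_1$, a contradiction. Hence the core play is safe.

A Nash equilibrium defines a constant exact play. By Theorem 4(a), this play falls under the first case. So $e$ is the only equilibrium.

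*Part* (a). Since $e$ is strict, there is $\kappa>0$ such that $e^p$ leads all other actions by at least $\kappa t$ whenever $e^{\bar p}$ has frequency at least $1-\kappa$. By (1), at such times $t$ the weight of $e^p$ is $1-o(1)$ as $t\to\infty$. Consequently, if both equilibrium frequencies exceed $1-\kappa$ at a sufficiently late time, they do so forever, and $x(t)\to e$.

Let $N\in\mathcal H$, and take a scaling limit of the given play. By Lemma 2 and Theorem 4(a), it falls under the first case above. Both of its equilibrium frequencies therefore exceed $1-\kappa$ at some time. The same holds for the given play at arbitrarily late times, which proves (a).

*Part* (b). Let $N\notin\mathcal H$. The time $\tau$ in Definition 2 is at least $t/2$. By (1), a starter is on with weight at most $2C/(B\sqrt t)$ at time $t\ge1$. Hence
$$0\le B(S^p(t)-\alpha)\le4C\sqrt t.$$
Let $X$ be the counts of the $\Gamma'$-actions. Define
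$$u=2+\frac{t-1}{\alpha B},\qquad\widetilde X(u)=X^\circ+\frac{X(t)-X(1)}{\alpha B},\qquad t\ge1,$$
and put $\widetilde X(u)=uX^\circ/2$ for $u\le2$. This is a play of $\Gamma'$.

The scores of the $\Gamma'$-actions in $G$ at time $\tau$ equal $\alpha BA'^p\widetilde X^{\bar p}(u)+O(C\sqrt t)$. Since $t\le\alpha Bu$, the new play has slack $\gamma\sqrt u$ on $[2,\infty)$, where $\gamma=O(C/\sqrt B)$. We choose $B$ so that $\gamma$ is small. All quantities below refer to the new play.

Suppose that there is a first time $u_1>2$ at which $E^p(u_1)=\theta u_1/8$ for some $p$. On $[2,u_1]$, the action "on" of each latch and stopper trails by at least $\theta u/8$. By (1), their on-counts are $O(\gamma\sqrt u)$. The bonuses are therefore $O(\gamma\sqrt u)$ as well. Thus the core agents perform a play of $\Gamma$ with slack $O(\gamma\sqrt u)\le\delta^2\sqrt u$ on $[2,u_1]$.

Continue this play of $\Gamma$ beyond $u_1$ by best responses updated at short intervals, so that the bound $\delta^2\sqrt u$ remains valid. Theorem 4(b) gives $h^p(u)\le-u$ on $[2,u_1]$. The action "on" of each alarm then trails by at least $u/2$, even with the bonus. Its count is also $O(\gamma\sqrt u)$. Hence $E^p(u_1)=O(\gamma\sqrt{u_1})<\theta u_1/8$, a contradiction.

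It follows that $E^p(u)<\theta u/8$ for all $u\ge2$. By (1), each stopper is on with weight $O(\gamma/\sqrt u)$. This is at most $1/2$ and tends to zero. Since the stopper is on in $e^p$, part (b) follows. □

5.1. *Dynamics of the clock.* In $\Gamma$, the clock scores depend only on the clock counts. While the opponent plays $j$, the scores of the actions $j+1$, $j-1$ and $j+3$ grow at rates $a$, $a-1$ and $0$, respectively. We also have

$$V_k-V_{k+2}=aZ_{k-1}-Z_{k+1}-(a-1)Z_{k+3}=(a+1)Z_{k-1}-(a-2)Z_{k+3}-t. \tag{6}$$

Call a period during which the actions $n,n+1$ are played *phase $n$*. Suppose that the phases follow each other in order and that each switch occurs at a tie. Action $k$ is abandoned at the end of phase $k$. Its deficit relative to its owner's current action then changes at the rates

$$1,\quad a-1,\quad a,\quad-1\qquad\text{in the phases }k+1,\ k+2,\ k+3,\ k+4, \tag{7}$$

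after which it is played again.

For the ideal clock, $Z^*_{-2}(1)=r^3/(r^4+r^2+1)$ and $Z^*_2(1)=r^{-2}Z^*_{-2}(1)$. By (6), the equality $V_{-1}(1)=V_1(1)$ is equivalent to
$$(r-1)\bigl(r^3-ar^2-(a-1)r-1\bigr)=0,$$
which holds by (3). By scaling, every switch of the ideal clock occurs at a tie. By (7), an action trails strictly between the time it is abandoned and the time it is resumed. In particular, the ideal clock is exact.

LEMMA 3. *In a safe exact play of $\Gamma$, the clock eventually runs through the phases in order. For some $T>0$, the functions $Z(Tr^{6j}t)/(Tr^{6j})$ converge to $Z^*(t)$ as $j\to\infty$.*

PROOF. A player's three clock scores are obtained from the opposing counts by an invertible circulant matrix. They are all equal only if these counts all equal $t/3$. That would give $h^p\ge2t$. So at every positive time each clock agent has one or two best responses.

Call a time *aligned* if the best response sets are $\{k\}$ and $\{k+1\}$ for some $k$. Suppose that there is no aligned time. For almost every $t$, the derivative $z=Z'(t)$ exists and is supported on best responses. Also, for almost every $t$, scores which are equal at $t$ have equal derivatives there. Consider such a time.

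Suppose that one agent has the best responses $k$ and $k+2$. By (6),
$$az_{k-1}=z_{k+1}+(a-1)z_{k+3}.$$
Thus $z_{k-1}>0$, and the opponent also has two best responses. If they were $k-1$ and $k+1$, the same argument would give $z_{k-2}>0$, although $k-2$ is not a best response. Hence $z_{k+1}=0$ and $z_{k-1}=(a-1)/(2a-1)$. The best score grows at the rate
$$a(a-1)/(2a-1)<(2a-1)/4,$$
and the same applies to the opponent.

If neither agent has a tie, their best responses are $k$ and $k+3$ for some $k$, and both best scores grow at rate 0. It follows that the best score of player 0 at time $t$ is at most $(2a-1)t/4$. But the three scores of this player add up to $(2a-1)t$. This contradiction shows that an aligned time exists.

From that time on, $k$ and $k+1$ are played. The lead of $k+1$ increases, $k+4$ falls further behind $k$, and $k+2$ gains on $k$ at rate 1. When $k+2$ catches up, $k+1$ is still the opponent's only best response. So $k+2$ takes the lead at once, and phase $k+1$ begins. The argument repeats.

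By (7), the lengths of the phases eventually satisfy
$$\tau_{n+3}=a\tau_{n+2}+(a-1)\tau_{n+1}+\tau_n.$$
They are positive, and the companion matrix is primitive with Perron root $r$, by (3). Hence $\tau_nr^{-n}$ has a positive limit. Phase $n$ therefore begins at time $(T+o(1))r^n$ for some $T>0$, which gives the assertion. □

We next show that the ideal clock is stable under small slack.

LEMMA 4. *Let $\epsilon,\eta>0$ be small. Suppose that $\|Z(2)-Z^*(2)\|\le\epsilon$ and that the play has slack $\eta^2$ on $[2,3r]$. Then $Z-Z^*=O(\epsilon+\eta)$ on $[2,3r]$. Moreover, there is $\omega$ with $|\omega-r|\le2r\epsilon$ such that*
$$\bigl\|Z(2\omega)/\omega-Z^*(2r)/r\bigr\|\le20\epsilon/r+O(\eta).$$

PROOF. Put $\omega=(a+1)Z_{-1}(2)-(a-2)Z_3(2)$. For the ideal clock this expression equals $r$, by (6). So $|\omega-r|\le2r\epsilon\le r/2$.

Let $\bar Z$ start from $Z(2)$, play $0,1$ until time $\omega$, and play $1,2$ afterwards. Then $\bar Z-Z^*=O(\epsilon)$ on $[2,3r]$. Along $\bar Z$ we have $V_0-V_2=\omega-t$.

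On $[2,3r]$, in the ideal clock, action 1 leads and action 4 trails by a computable positive margin. Half of this margin is retained as long as $Z$ stays within a fixed small distance of $\bar Z$. During that time, (1) shows that player 1 spends time $O(\eta^2)$ on actions other than 1. The scores of player 0 are therefore within $O(\eta^2)$ of their values along $\bar Z$.

When $|t-\omega|\ge\eta$, the action prescribed for player 0 by $\bar Z$ then leads by at least $\eta/2$. By (1), player 0 departs from this prescription for total time $O(\eta)$. So $Z-\bar Z=O(\eta)$, and for small $\eta$ the fixed distance is never reached. This proves the first assertion.

At time $2\omega$, the four quantities $\bar Z_3$, $\bar Z_4$, $\bar Z_5$ and $\omega-\bar Z_0$ equal $Z_3(2)$, $Z_4(2)$, $Z_5(2)$ and $Z_2(2)+Z_4(2)$, respectively. Each is a number $w\in[0,2]$ within $2\epsilon$ of its ideal value $w^*$. Thus
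$$\Bigl|\frac w\omega-\frac{w^*}r\Bigr|\le\frac{2|\omega-r|}{\omega r}+\frac{2\epsilon}r\le\frac{10\epsilon}r.$$
The normalized counts of each player add up to 2. The errors in the remaining two coordinates are therefore at most $20\epsilon/r$. □

LEMMA 5. *Let $\delta$ be small. Suppose that $Z(2)=Z^*(2)$ and that the play has slack $\delta^2\sqrt t$ on $[2,\infty)$. Then there is $T=1+O(\delta)$ such that*
$$Z(t)=TZ^*(t/T)+O(\delta t^{3/4}),\qquad t\ge2.$$

PROOF. Put $c_0=1$. Given $c_n$, consider the counts $Z_{k+n}(c_nt)/c_n$, $k\in\mathbb Z_6$. Let $\epsilon_n$ be their distance from $Z^*$ at time 2. Their slack on $[2,3r]$ is $O(\delta^2c_n^{-1/2})$. Apply Lemma 4 to them, and put $c_{n+1}=\omega c_n$. As long as $c_n\ge r^n/2$ and $\epsilon_n$ is small, this gives
$$\epsilon_{n+1}\le20\epsilon_n/r+O(\delta r^{-n/4}),\qquad|c_{n+1}/(rc_n)-1|\le2\epsilon_n.$$
We have $\epsilon_0=0$ and $20/r\le r^{-1/4}/2$. Hence $\epsilon_n=O(\delta r^{-n/4})$ and $c_nr^{-n}=1+O(\delta)$, uniformly in $n$. For small $\delta$, the two conditions therefore hold for every $n$.

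The limit $T=\lim c_nr^{-n}$ exists, and $T_n:=c_nr^{-n}=T+O(\delta r^{-n/4})$. By Lemma 4, on $[2c_n,2c_{n+1}]$ the counts are within $O(\delta r^{3n/4})$ of $T_nZ^*(t/T_n)$. Since $Z^*$ is Lipschitz and $Z^*(0)=0$, replacing $T_n$ by $T$ changes this expression by $O(t|T_n-T|)$. The assertion follows. □

5.2. *Dynamics of the gates.* For $m\in\mathbb Z$ and $p\equiv m\pmod2$, put
$$J_m=[2s_{m-1},2s_m],\qquad\xi_m=W^{\bar p}(2s_{m-1})/s_m,\qquad\zeta_m=W^p(2s_{m-1})/s_{m-1}.$$
The interval $J_m$ contains one window of player $p$ and meets no other window.

LEMMA 6. *Let $\eta>0$ be small. Suppose that $\|Z-Z^*\|\le\eta s_m$ on $J_m$, and that the play has slack $\eta^2s_m$ on $J_m$ outside a set of measure at most $\eta s_m$. Then $W^{\bar p}(t)/s_m=\xi_m+O(\eta)$ on $J_m$, and*
$$(\xi_{m+1},\zeta_{m+1})=(F(\xi_m)+\lambda\zeta_m,\ \xi_m)+O(\eta).$$

PROOF. Divide time and counts by $s_m$, so that the interval becomes $[2r^{-3},2]$. On this interval the ideal $\varphi^{\bar p}$ is bounded above by a negative constant. Every gate has an off action with score 0. By (1), each gate of $\bar p$ is on for time $O(\eta)$. This proves the assertions about $W^{\bar p}$ and $\zeta_{m+1}$.

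Consider a gate of $p$ with list $\mathcal L$. For the same reason, it is on for time $O(\eta)$ during $[2r^{-3},r^{-2}]$. On $[r^{-2},2]$, by (4), its action "on" has score $1-2|t-1|+O(\eta)$. Its best off action has score $w+O(\eta)$, where
$$w=\max\Bigl(0,\ 1-\min_{\ell\in\mathcal L}\ell(\xi_m)\Bigr).$$
Outside a set of times of measure $O(\eta)$, the difference of these two scores has the sign of $1-2|t-1|-w$ and absolute value at least $\eta$. By (1), the gate is on for time
$$\max(0,1-w)+O(\eta)=\Bigl\langle\min_{\ell\in\mathcal L}\ell(\xi_m)\Bigr\rangle+O(\eta).$$

We now undo the scaling and use (5). The increment of $W^p$ over $J_m$ is $s_{m+1}(F(\xi_m)+O(\eta))$. Its initial value is $s_{m-1}\zeta_m=s_{m+1}\lambda\zeta_m$. This gives the formula for $\xi_{m+1}$. □

5.3. *Completion of the proof.*

PROOF OF THEOREM 4. (a) By Lemma 3, a safe exact play is not constant. Suppose that such a play exists. Take a scaling limit along a subsequence of the times $Tr^{6j}$ of Lemma 3. The limit has the ideal clock and is exact by Lemma 2. It is safe because $h^p$ is continuous and positively homogeneous in the counts.

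Lemma 6 applies to this limit for every $m\in\mathbb Z$ and arbitrarily small $\eta$. Therefore
$$\xi_{m+1}=F(\xi_m)+\lambda\xi_{m-1},\qquad W^{\bar p}(s_m)=s_m\xi_m,$$
where $p\equiv m\pmod 2$. At time $s_m$ we have $\varphi^p=\sigma^p=s_m$. If $\xi_m\notin\Omega$, then $D(\xi_m)<0$ and $h^p(s_m)\ge2s_m$, contrary to safety. So the whole sequence lies in $\Omega$. By Proposition 1(a), $N\notin\mathcal H$.

(b) Take $T$ from Lemma 5 and replace the counts by $X(Tt)/T$. We must prove $h^p(t)\le-t$ for $t\ge2/T$. The new counts at time 2 are $X^\circ+O(\delta)$, so $(\xi_1,\zeta_1)=(\xi^\circ,\zeta^\circ)+O(\delta)$. For $t\ge\min(2,2/T)$, the clock is within $O(\delta t^{3/4})$ of $Z^*$. For $t\ge2$, the slack is $O(\delta^2\sqrt t)$, except possibly on an initial interval of length $O(\delta)$.

Lemma 6 therefore applies for every $m\ge1$ with $\eta=O(\delta r^{-3m/4})$. Since $r^{3/4}\ge2b$, the hypotheses of Proposition 1(b) hold for small $\delta$. Thus $D(\xi_m)\ge\mu$ for all $m\ge1$.

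It remains to bound $h^p$. While an ideal clock agent plays $k$, we have $t\ge r^{k-1}$ and $Z^*_{k-4}(t)\le r^{k-3}\le t/r^2$. The first term of $h^p$ is therefore at most $(15r^{-2}-3+O(\delta))t\le-t$.

Outside the windows of player $p$, we have $4\varphi^p-2t\le(-2+O(\delta))t\le-t$. Since $2/T>3/2$, only the windows with $m\ge1$ remain. In such a window, (4) and Lemma 6 give
$$2\sigma^p-4D(W^{\bar p},\sigma^p)/\mu\le(-2+O(\delta))s_m\le-3s_m/2\le-t.$$
So the second term of $h^p$ is also at most $-t$. □

**6. Conclusion.** The two-player games in which fictitious play converges cannot be recognized by an algorithm, even at a fixed size and with a unique, strict equilibrium. The same is true for multiplicative weights. Our $d$ is very large, because a player's action set is a product over many agents, and the smallest size at which undecidability occurs remains to be found. In particular, we do not know whether the property is decidable for $3\times3$ games. The construction also uses exact relations among the payoffs. It therefore leaves open whether some procedure, given arbitrarily accurate approximations of the payoffs, decides the property for almost every game.
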